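# Schur-finiteness of Hecke functors and the metaplectic vanishing conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the metaplectic vanishing conjecture of Gaitsgory and Lysenko. For every reductive group and every metaplectic parameter, in particular at every rational level, the Hecke action on the category of all twisted D-modules on $\mathrm{Bun}_G$ factors through quasi-coherent sheaves on the stack of twisted de Rham local systems for the metaplectic dual group. A growth estimate shows that every compact Hecke operator is killed by a Schur functor. A Tannakian argument shows that this finiteness forces the factorization. The proof uses no Kac–Moody representations or opers, and it also gives a new proof in the untwisted case.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $0$. Let $X$ be a smooth projective connected curve of genus $g$, and $G$ a connected reductive group.

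Zhao [Zh] identified the parameters of quantum geometric Langlands with factorization tame twistings on the affine Grassmannian, and classified the underlying factorization gerbes. The purpose of these parameters is a spectral description of twisted D-modules on $\mathrm{Bun}_G$. Its basic form is a conjecture of Gaitsgory and Lysenko [GL, §9], which we prove.

Fix a *metaplectic parameter*: a factorization gerbe $\mathcal G$ on $\mathrm{Gr}_G$, banded by a finite subgroup of $k^\times$. Put
$$\mathcal C=\mathrm{D}_{\mathcal G\otimes\det^{1/2}}(\mathrm{Bun}_G).$$
The categories $\mathrm D_\kappa(\mathrm{Bun}_G)$ with $\kappa$ rational are of this form. Let $(H,\mathcal G_Z,\epsilon)$ be the metaplectic dual datum of [GL]. Let $\mathrm{LS}$ be the derived stack of $\mathcal G_Z$-twisted de Rham $H$-local systems on $X$.

The Ran version $\mathcal A$ of twisted $\mathrm{Rep}(H)$ acts on $\mathcal C$ by Hecke functors. It also has a symmetric monoidal functor $\mathrm{Loc}:\mathcal A\to\mathrm{QCoh}(\mathrm{LS})$.

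**Theorem A (metaplectic vanishing conjecture).** *Every object in the kernel of $\mathrm{Loc}$ acts by zero on $\mathcal C$. The Hecke action factors uniquely through an action of $\mathrm{QCoh}(\mathrm{LS})$ on $\mathcal C$.*

There is no restriction on $G$, $\mathcal G$ or $g$, and no holonomicity or singular support condition.

### Previous results

- For trivial $\mathcal G$, Theorem A is the generalized vanishing theorem of Drinfeld and Gaitsgory [Ga2, Theorem 4.5.2]. It is the starting point of the proof of the geometric Langlands conjecture [GR]. Its proof uses Kac–Moody localization and opers at the critical level.
- The Betti analogue concerns only sheaves with nilpotent singular support. It is due to Nadler and Yun [NY], and in the metaplectic case to Park [Pa]. These proofs use local constancy of Hecke functors along $X$, which fails for general D-modules.
- Bogdanova [Bo] proved, for adjoint $G$ at rational level and *assuming* Theorem A, that quantum Whittaker coefficients are conservative on Whittaker-tempered twisted D-modules. Theorem A removes this assumption.
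- A proof of the quantum Langlands equivalence for simple $G$ at irrational level has been announced in [OA]. There $H$ is trivial and Theorem A has no content.

We do not prove the quantum Langlands equivalence at rational level. Theorem A constructs the actions that this equivalence is conjectured in [GL] to intertwine.

### The two steps

An object of a symmetric monoidal category is *Schur-finite* if some Schur functor $\mathbb S_\lambda$ kills it. Theorem A follows from two results.

**Theorem B.** *For every compact $a\in\mathcal A$, some $\mathbb S_\lambda(a)$ acts by zero on $\mathcal C$.*

**Theorem C.**

1. *A symmetric monoidal functor $f:\mathcal A\to\mathcal B$, with $\mathcal B$ rigid, factors through $\mathrm{Loc}$ if and only if $f(a)$ is Schur-finite for every compact $a$.*
2. *$\mathrm{Loc}$ identifies $\mathrm{QCoh}(\mathrm{LS})$ with the quotient of $\mathcal A$ by the compact objects in its kernel.*

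That $\mathrm{Loc}$ is a localization is known in the untwisted case [Ga2, Proposition 4.3.4]. We do not assume it.

Several ideas are borrowed. The principle that exponential growth implies Schur-finiteness, and the splitting algebras of §4, are Deligne's [De]. The growth bound is modelled on the finiteness of categorical entropy [DHKK]. Symmetric powers of a single Hecke functor already play a central role in Gaitsgory's vanishing theorem for $GL_n$ [Ga1].

## 2. Conventions and quoted results

### 2.1. Tensor categories

DG categories are $k$-linear and presentable, and functors between them are continuous unless they arise as right adjoints. "Tensor" means symmetric monoidal. A tensor DG category $\mathcal B$ is *rigid* if it is compactly generated and its compact objects $\mathcal B^c$ are exactly the dualizable ones.

For a commutative algebra $S\in\mathcal B$, the category $\mathrm{Mod}_S(\mathcal B)$ is rigid and is generated by $S\otimes\mathcal B^c$.

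For a thick tensor ideal $I\subset\mathcal B^c$, write $\mathcal B/I$ for the quotient by the localizing subcategory generated by $I$. It is the category of modules over an idempotent algebra. Its compact objects are retracts of images of compact objects, and the compact objects of $\mathcal B$ that vanish in it are exactly those of $I$ [Ne].

A dualizable $W$ is a retract of $W\otimes W\otimes W^\vee$. Hence $W^{\otimes n}=0$ implies $W=0$.

Let $d_\lambda$ be the dimension of the irreducible representation of the symmetric group $\Sigma_n$ attached to $\lambda$. Then
$$W^{\otimes n}\simeq\bigoplus_{|\lambda|=n}\mathbb S_\lambda(W)^{\oplus d_\lambda},\qquad \sum_{|\lambda|=n} d_\lambda\ge\sqrt{n!}.\tag{1}$$
If $\mathbb S_\lambda W=0$, then $\mathbb S_\mu W=0$ for all $\mu\supset\lambda$. Schur-finite objects are stable under sums, retracts, shifts, tensor products and cones [De, §1], [Maz].

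We use two further facts.

**Frames** [Iw, Theorem 3.1]. Tensor functors $\mathrm{Rep}(GL_r)\to\mathcal B$ are classified, through the standard representation, by objects $W$ with $\Lambda^{r+1}W=0$ and $\Lambda^rW$ invertible. The image $S$ of $\mathcal O(GL_r)$ is then a commutative algebra containing $\mathbf 1$ as a direct summand, and $S\otimes W\simeq S^{\oplus r}$. We call it the *frame algebra* of $W$.

**Descent** [Mat, §3]. A commutative algebra $S$ is *descendable* if the thick tensor ideal it generates contains $\mathbf 1$. In that case $\mathcal B\simeq\mathrm{Tot}\,\mathrm{Mod}_{S^{\otimes(\bullet+1)}}(\mathcal B)$. Descendability is transitive and is preserved by tensor functors and finite tensor products. Frame algebras are descendable.

### 2.2. The category $\mathcal A$

The gerbe $\mathcal G_Z$ is induced from a gerbe on $X$ banded by a finite central subgroup $Z_0\subset H$. It defines a twisted form $\mathfrak B\to X_{\mathrm{dR}}$ of $BH\times X_{\mathrm{dR}}$. The stack $\mathrm{LS}$ is the stack of sections of $\mathfrak B$. Put $\mathcal R=\mathrm{QCoh}(\mathfrak B)$, and write $\mathfrak B_Y$ for the base change to $Y\to X_{\mathrm{dR}}$.

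We use the unital Ran category, as in [AGKRRV, §§8, 11]:
$$\mathcal A=\operatorname*{colim}_{I\to J}\ \bigotimes_{j\in J}\mathrm{QCoh}(\mathfrak B^{I_j}).$$
The colimit is over the twisted arrow category of finite sets, and the powers of $\mathfrak B$ are taken over $X_{\mathrm{dR}}$.

Tensor functors $f:\mathcal A\to\mathcal B$ are the same as $\mathrm D(X)$-linear tensor functors $E_f:\mathcal R\to\mathcal B\otimes\mathrm D(X)$. Since $X_{\mathrm{dR}}$ is 1-affine [Ga3], these are in turn compatible families of $\mathrm{QCoh}(Y)$-linear tensor functors
$$E_f:\mathrm{QCoh}(\mathfrak B_Y)\to\mathcal B\otimes\mathrm{QCoh}(Y),\tag{2}$$
for affine schemes $Y\to X_{\mathrm{dR}}$ of finite type. We write $E=E_{\mathrm{id}}$. The functor $\mathrm{Loc}$ corresponds to the universal local system.

In [GL] the non-unital Ran category is used. Its Hecke action and its functor to $\mathrm{QCoh}(\mathrm{LS})$ both factor through $\mathcal A$, so Theorem A implies the statement made there.

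Let $V$ be an irreducible representation of $H$. Its central character turns $\mathcal G_Z$ into a $\mathbb G_m$-gerbe on $X$, which is trivial by Tsen's theorem. Tensoring $V$ with a twisted line bundle therefore gives a vector bundle $\mathcal V$ on $\mathfrak B_X$. Fix one for each $V$. For a line bundle $L$ on $X$ put
$$W_V(L)=\Gamma(X,E(\mathcal V)\otimes L)\in\mathcal A .$$
This is the image in $\mathcal A$ of the object of $\mathcal R$ induced, as a right D-module, from $\mathcal V\otimes L$. It is dualizable, because $E(\mathcal V)$ is dualizable and $X$ is smooth and proper.

The transition functors in the colimit are restrictions of representations and proper direct images, so they preserve compactness. The induced objects compactly generate $\mathcal R$. Line bundles of large degree generate $\mathrm{Perf}(X)$. Hence:

**(R)** *$\mathcal A$ is rigid. The category $\mathcal A^c$ is generated by $\mathbf 1$ and the $W_V(L)$ under tensor products, shifts, cones and retracts. It suffices to take $\deg L$ above any prescribed bound depending on $V$.*

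### 2.3. The Hecke action

Let $\mathrm{Hk}_G$ classify a point of $X^n$ and a modification $\mathcal P'\dashrightarrow\mathcal P$ of $G$-bundles at that point. Let $s$ and $t$ record $\mathcal P'$ and $\mathcal P$. A twisted spherical D-module $\mathcal K$ on $\mathrm{Gr}_{G,X^n}$ acts on $\mathcal C$ by
$$F\star\mathcal K=t_*(s^!F\otimes^!\mathcal K).$$

We use the metaplectic Satake functor [FL], [Re], [GL, §§5, 6, 9] through the following properties.

**(S1)** The weight lattice of $H$ has finite index in the coweight lattice of $G$, and the coroots of $H$ are rational multiples of the roots of $G$. There is a unital monoidal factorization functor $\mathrm{Sat}$ from the factorization category of $\mathcal R$ to the twisted spherical category. It defines the action of $\mathcal A$ on $\mathcal C$. The kernel attached to $V$ is supported on the Schubert variety of its highest weight.

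**(S2)** Let $P$ be a parabolic subgroup with Levi quotient $M$. There is an induced metaplectic parameter for $M$, and the gerbes for $G$ and $M$ are identified over $\mathrm{Gr}_P$ and $\mathrm{Bun}_P$. The dual group of $M$ is a Levi subgroup of $H$, so there is a tensor functor $\mathrm{Res}:\mathcal A\to\mathcal A_M$. Let $J$ be $!$-restriction to $\mathrm{Gr}_P$ followed by $*$-pushforward to $\mathrm{Gr}_M$. Up to a cohomological shift on each component, $J\circ\mathrm{Sat}_G\simeq\mathrm{Sat}_M\circ\mathrm{Res}$ over the Ran space.

In these statements the commutativity constraint of $\mathcal R$ is modified by the sign rule attached to $\epsilon$. This does not change the monoidal category $\mathcal A$, or its action. Its only effect below is that the $\Sigma_n$-action on $W_V(L)^{\otimes n}$ may be twisted by the sign character.

## 3. Proof of Theorem B

We argue by induction on the semisimple rank of $G$, for all parameters at once. Let $I\subset\mathcal A^c$ be the thick tensor ideal of objects acting by zero. By (R) and the stability properties of Schur-finiteness in $\mathcal A/I$, it suffices to treat
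$$T=W_V(L).$$
For an open substack $U\subset\mathrm{Bun}_G$, write $\mathcal C(U)$ for twisted D-modules on $U$.

### 3.1. Constant terms

Let $\mathrm{CT}_P=q_*p^!$, where $\mathrm{Bun}_G\xleftarrow{p}\mathrm{Bun}_P\xrightarrow{q}\mathrm{Bun}_M$.

**Lemma 3.1.** *There is a partition $\lambda_0$ with $\mathrm{CT}_P(\mathbb S_{\lambda_0}(T)F)=0$ for all $F\in\mathcal C$ and all proper standard parabolics $P$.*

*Proof.* Let $\mathcal K$ be a spherical kernel over $X^n$ with support of finite type. By base change, $p^!(F\star\mathcal K)$ is a direct image from $\mathrm{Bun}_P\times_{\mathrm{Bun}_G,t}\mathrm{Hk}_G$.

This stack is stratified by the stacks $\mathrm{Hk}_P^\mu$ of modifications of $P$-bundles of degree $\mu\in\pi_1(M)$. The stratification is a twisted form of that of $\mathrm{Gr}_G$ by the components of $\mathrm{Gr}_P$. Only finitely many strata meet the support of $\mathcal K$.

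Factor the map $q\circ t$ on a stratum as
$$\mathrm{Hk}_P^\mu\longrightarrow\mathrm{Bun}_P\times_{\mathrm{Bun}_M,s}\mathrm{Hk}^\mu_M\longrightarrow\mathrm{Hk}^\mu_M\xrightarrow{\ t\ }\mathrm{Bun}_M .$$
The first map is a twisted form of $\mathrm{Gr}^\mu_P\to\mathrm{Gr}^\mu_M$, and the second is a base change of $q$. Apply base change and the projection formula to each. We find that $\mathrm{CT}_P(F\star\mathcal K)$ has a finite filtration with graded pieces
$$\mathrm{CT}_P(F)\star J(\mathcal K)^\mu .$$
The filtration is functorial in $\mathcal K$ and compatible with permutations of $X^n$.

Take for $\mathcal K$ the $\Sigma_n$-equivariant kernel of $T^{\otimes n}$. Pass to the $\lambda$-isotypic part, where $\lambda$ is a square partition, so that a sign twist has no effect. By (S2), the graded pieces become shifts of direct summands of
$$\big(\mathbb S_\lambda(\mathrm{Res}\,T)\,\mathrm{CT}_P(F)\big)^{\oplus d_\lambda}.$$
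The object $\mathrm{Res}\,T$ is compact. By induction, these pieces vanish for all $F$ once $\lambda$ is large. There are finitely many $P$. ∎

Put $c_0=\max(0,2g-2)$. Only finitely many Harder–Narasimhan types $\nu$ of $G_{\mathrm{ad}}$-bundles satisfy $\langle\alpha,\nu\rangle\le c_0$ for all simple roots $\alpha$. Choose a quasi-compact open substack of $\mathrm{Bun}_{G_{\mathrm{ad}}}$ containing these strata. Let
$$j:U\hookrightarrow\mathrm{Bun}_G$$
be its preimage. Then $U$ meets each connected component in a quasi-compact substack. The next lemma is standard; compare [DG2].

**Lemma 3.2.** *If $\mathrm{CT}_P(F)=0$ for all proper standard $P$, then $F\simeq j_*j^*F$.*

*Proof.* Let $\mathfrak n$ be the nilradical of $\mathrm{Lie}(P)$. Over the open locus in $\mathrm{Bun}_M$ where $H^1(X,\mathfrak n_{\mathcal P_M})=0$, the map $q$ is a unipotent gerbe. There $q_*$ is an equivalence, also on twisted D-modules, since the twisting is pulled back from $\mathrm{Bun}_M$. So $p^!F$ vanishes over this locus.

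A bundle outside $U$ has type $\nu$ with $\langle\alpha,\nu\rangle>c_0$ for some simple $\alpha$. Its canonical reduction induces a reduction to the corresponding maximal parabolic. All slopes of $\mathfrak n_{\mathcal P_M}$ then exceed $2g-2$, so this reduction lies over the locus above.

Thus the $!$-fibres of $F$ vanish at all field-valued points outside $U$. Hence its $!$-restriction to the complement of $U$ is zero. ∎

Define a thick tensor ideal
$$\mathcal J=\{a\in\mathcal A^c:\ aF\in j_*\mathcal C(U)\text{ for all }F\in\mathcal C\}.$$
The two lemmas give $\mathbb S_{\lambda_0}(T)\in\mathcal J$. If $G$ is a torus, then $U=\mathrm{Bun}_G$ and no induction hypothesis is needed.

### 3.2. Two finiteness lemmas

**Lemma 3.3.** *If $U'\subset\mathrm{Bun}_G$ is a quasi-compact open substack, then $\mathcal C(U')$ has a single compact generator.*

*Proof.* The category $\mathcal C(U')$ is a direct summand of the category of D-modules on the total space of the gerbe. So it suffices to treat $\mathrm D(\mathcal Y)$ for a finite type stack $\mathcal Y$ with affine stabilizers. This category is compactly generated [DG1, Theorem 8.1.1]. We may assume $\mathcal Y$ reduced and use Noetherian induction.

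By [DG1, §10.3], some nonempty open $\mathcal Y^\circ$ has a finite étale cover $\mathcal Y'$ that is a unipotent gerbe over $Y\times BQ$, with $Y$ a scheme and $Q$ a connected affine group. After shrinking, $Y$ is smooth and affine.

Then $\mathrm D(\mathcal Y')\simeq\mathrm D(Y)\otimes\mathrm D(BQ)$. This has a compact generator, since $\mathrm D(BQ)$ is the category of modules over the homology algebra of $Q$ [DG1, §7.2]. Finite étale direct image is left adjoint to a continuous conservative functor. It therefore yields a compact generator $F$ of $\mathrm D(\mathcal Y^\circ)$.

By [Ne], $F\oplus F[1]$ extends to a compact object on $\mathcal Y$. Add to it the direct image of a compact generator of the closed complement. The sum is a compact generator. ∎

**Lemma 3.4.** *Let $\Psi:\mathcal C\to\mathcal C'$ have a continuous right adjoint $\Psi^R$. Suppose that $\Psi$ kills $\ker j_1^*$ for an open embedding $j_1$. Then $\Psi\simeq\Psi j_{1*}j_1^*$, and $\Psi j_{1*}$ preserves compact objects.*

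*Proof.* The first claim is clear. The functor $\Psi^R$ takes values in $(\ker j_1^*)^\perp$, which is the image of $j_{1*}$. So $\Psi j_{1*}$ has the continuous right adjoint $j_1^*\Psi^R$. ∎

Let $a\in\mathcal J$. Its dual is a retract of $a\otimes a^\vee\otimes a^\vee$, so it also lies in $\mathcal J$. If $j^*F=0$, then
$$\mathrm{Hom}(aF,F')=\mathrm{Hom}(F,a^\vee F')=0$$
for all $F'$. Lemma 3.4 now gives:
$$a\simeq a\,j_*j^*,\quad\text{and } a\,j_*\text{ preserves compact objects}\qquad(a\in\mathcal J).\tag{3}$$

### 3.3. A generator up to translation

Fix $x\in X(k)$ and trivialize $\mathcal G_Z$ at $x$. Each element $\gamma$ of $\Omega:=\mathrm{Hom}(H,\mathbb G_m)$ then defines an invertible object of $\mathcal A$.

By (S1), $\Omega$ has finite index in the lattice of central cocharacters of $G$. It therefore embeds in $\pi_1(G)=\pi_0(\mathrm{Bun}_G)$ with finite index. The object $\gamma$ acts by an autoequivalence covering the translation of $\mathrm{Bun}_G$ by $\mathcal O(\gamma x)$, and this translation preserves $U$.

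Let $\mathrm{Bun}^0$ be the union of the components indexed by a set of representatives of $\pi_1(G)/\Omega$. Put $U^0=U\cap\mathrm{Bun}^0$. Then $U^0$ is quasi-compact and $U=\bigsqcup_\gamma\gamma U^0$.

The support of $T$ is of finite type over $\mathrm{Bun}_G$ and changes the degree in finitely many ways. So there is a quasi-compact open $U'\subset\mathrm{Bun}^0$ that contains $U^0$ and every bundle in $\mathrm{Bun}^0$ joined to $U$ by a modification in this support. Let $j':U'\hookrightarrow\mathrm{Bun}_G$ be the inclusion. Choose a compact generator $F'$ of $\mathcal C(U')$ and put
$$F_0=j'_*F'.$$

The restriction of $F'$ is a compact generator of $\mathcal C(U^0)$. Hence the objects $j^*(\gamma F_0)$, for $\gamma\in\Omega$, compactly generate $\mathcal C(U)$.

Let $\mathrm{pr}_0$ be the projection of $\mathcal C$ onto objects supported on $\mathrm{Bun}^0$. The functor $j^*T\,\mathrm{pr}_0$ has the continuous right adjoint $\mathrm{pr}_0T^\vee j_*$. It kills $\ker j'^*$, by the choice of $U'$. By Lemma 3.4, $j^*(TF_0)$ is compact.

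Consequently, for some integer $c$, the object $j^*(TF_0)$ is a retract of an iterated extension of $c$ shifts of objects $j^*(\gamma F_0)$. Apply $aj_*$, and use (3) and the commutativity of $\mathcal A$. We obtain the key statement, in which **$c$ does not depend on $a$**:

**(∗)** *For every $a\in\mathcal J$, the object $aF_0$ is compact, and $(a\otimes T)F_0$ is a retract of an iterated extension of $c$ shifts of objects $\gamma(aF_0)$.*

### 3.4. The growth argument

Choose a smooth surjection $\pi:Z\to U^0$ from a smooth affine scheme on which the gerbe is trivial. Define an exact functor
$$\Phi:\mathcal C\to\mathrm D(Z),\qquad\Phi(F)=\bigoplus_{\gamma\in\Omega}\pi^!\big((\gamma F)|_{U^0}\big).$$
We have $\Phi(\gamma F)\simeq\Phi(F)$. Moreover, $\Phi(F)=0$ if and only if $j^*F=0$. If $F$ is compact, it lives on finitely many components, and $\Phi(F)$ is a bounded complex with coherent cohomology.

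For $a\in\mathcal J$, let $\delta(a)$ be the dimension of the characteristic variety of $\Phi(aF_0)$. Set $\delta(a)=-\infty$ if this object is zero.

If $\delta(a)=-\infty$, then $a$ acts by zero. Indeed, $aF_0\simeq j_*j^*(aF_0)=0$. So $aj_*$ kills all the generators $j^*(\gamma F_0)$ of $\mathcal C(U)$, and (3) applies.

If $\delta(a)\le d$, let $m_d(a)\in\mathbb Z_{\ge0}$ be the sum of the multiplicities of the $d$-dimensional components of the characteristic cycles of all cohomology modules of $\Phi(aF_0)$. Thus $m_d(a)=0$ exactly when $\delta(a)<d$.

These multiplicities are additive in short exact sequences of modules whose characteristic varieties have dimension at most $d$. On complexes they are therefore additive in direct sums and subadditive in triangles. By (∗), $\delta(a)\le d$ implies
$$\delta(a\otimes T)\le d,\qquad m_d(a\otimes T)\le c\,m_d(a).$$

Suppose $d=\delta(a)\ge0$. Iterating and using (1) gives
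$$\sum_{|\lambda|=n}d_\lambda\,m_d(a\otimes\mathbb S_\lambda T)=m_d(a\otimes T^{\otimes n})\le c^n\,m_d(a).$$
For large $n$ the right side is less than $\sqrt{n!}\le\sum d_\lambda$. So one of the integers $m_d(a\otimes\mathbb S_\lambda T)$ is zero. For this $\lambda$,
$$\delta(a\otimes\mathbb S_\lambda T)<\delta(a).$$

Start with $a=\mathbb S_{\lambda_0}T$ and repeat. After finitely many steps, a product $\mathbb S_{\lambda_0}T\otimes\cdots\otimes\mathbb S_{\lambda_r}T$ acts by zero. By the Littlewood–Richardson rule it has a direct summand $\mathbb S_\mu T$. This proves Theorem B. ∎

## 4. Points of Schur-finite categories

A *point* of a tensor DG category $\mathcal B$ is a tensor functor $\xi:\mathcal B\to\mathrm{Mod}_{K[u^{\pm1}]}$, where $K\supset k$ is a field and $\deg u=2$.

**Lemma 4.1.** *Let $\mathcal B\ne0$ be rigid and let $W\in\mathcal B^c$ be Schur-finite. There is a nonzero commutative algebra $S$ such that the $S$-module $S\otimes W$ is a finite sum of shifts of $S$. If $W\neq0$, the sum can be taken nonempty.*

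*Proof.* We follow Deligne and induct on $|\lambda|$, where $\mathbb S_\lambda W=0$. If $W=0$, take $S=\mathbf 1$. Assume $W\ne0$.

If $\mathrm{Sym}^nW=0=\Lambda^mW$, then (1) gives $W^{\otimes nm}=0$, which is impossible. Shifting $W$ exchanges symmetric and exterior powers and transposes $\lambda$. So we may assume $\mathrm{Sym}^nW\ne0$ for all $n$.

Let $e:\mathbf 1\to W\otimes W^\vee\to\mathrm{Sym}(W\oplus W^\vee)$ be the coevaluation. Its power $e^n$ is the coevaluation of $\mathrm{Sym}^nW$, with values in the direct summand $\mathrm{Sym}^nW\otimes\mathrm{Sym}^nW^\vee$. It is therefore nonzero. As $\mathbf 1$ is compact,
$$S_1=\mathrm{Sym}(W\oplus W^\vee)[e^{-1}]\neq0 .$$
The tautological maps $S_1\to S_1\otimes W\to S_1$ compose to $e$. Hence $S_1\otimes W\simeq S_1\oplus W'$.

Let $\mu$ be obtained by removing a box from $\lambda$. In $\mathrm{Mod}_{S_1}(\mathcal B)$, the object $\mathbb S_\mu W'$ is a summand of $\mathbb S_\lambda(S_1\oplus W')=0$. Apply the induction hypothesis to $W'$. ∎

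**Proposition 4.2.** *Let $\mathcal B$ be rigid, with all compact objects Schur-finite. A compact object that vanishes at every point is zero.*

*Proof.* Let $b\ne0$ be compact. Apply Lemma 4.1 first to $b$, and then transfinitely to all other compact objects. A filtered colimit of nonzero algebras is nonzero, because $\mathbf 1$ is compact.

We obtain $S\neq0$ such that every compact object of $\mathcal B$ becomes a finite sum of shifts of $S$, and $b$ becomes a nonempty such sum. So $\mathrm{Mod}_S(\mathcal B)$ is generated by its unit, and is $\mathrm{Mod}_R$ for a nonzero commutative DG algebra $R$. It remains to map $R$ to some $K[u^{\pm1}]$.

This is the height zero case of [BSY], and here is a proof. Replace $R$ by $R[u^{\pm1}]$.

- If $y\in H^{-1}(R)$, then $R\otimes_{k[y]}k\ne0$. Indeed, $k[y]$ is an exterior algebra, so $R$ is an extension of two shifts of this module.
- If $y\in H^0(R)$, then one of $R[y^{-1}]$ and $R\otimes_{k[y]}k$ is nonzero.

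Iterating transfinitely gives an $R$-algebra $R'$ with no odd cohomology and with $H^0(R')=K$ a field. Since $K/k$ is a filtered colimit of smooth algebras, $\tau^{\le0}R'\to K$ has a section. Thus $R'\simeq K[u^{\pm1}]$. ∎

## 5. Proof of Theorem C

### 5.1. Boundedness at points

**Lemma 5.1.** *Fix $V$. For every point $\xi$ of $\mathcal A$, the odd cohomology sheaves of $E_\xi(\mathcal V)$ vanish, and $\mathcal E=\mathcal H^0(E_\xi(\mathcal V))$ is a vector bundle on $X_K$. There is an integer $d_V$, independent of $\xi$, such that for $\deg L\ge d_V$,*
$$H^1(X_K,\mathcal E\otimes L)=0,\qquad\xi(W_V(L))\simeq K[u^{\pm1}]^{\oplus r},$$
*with $r$ independent of $\xi$.*

*Proof.* Put $n=\dim V$. The object $E_\xi(\mathcal V)$ is dualizable, so its cohomology sheaves are coherent and $2$-periodic. Its fibres are killed by $\Lambda^{n+1}$, so they have no odd part.

The long exact sequence for a uniformizer at each closed point now shows that $\mathcal H^1=0$ and that $\mathcal H^0$ is torsion-free. Thus $E_\xi(\mathcal V)$ is locally free. Its rank is $n$, because $\Lambda^n\mathcal V$ is invertible.

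Let $N=|Z_0|$. There is a line bundle $L_0$ on $X$, namely the $N$-th power of the twisted line bundle defining $\mathcal V$, such that $\mathcal V^{\otimes N}\otimes L_0^{-1}$ descends to $\mathfrak B$. Hence $\mathcal F=\mathcal E^{\otimes N}\otimes L_0^{-1}$ has a connection. In particular $\deg\mathcal F=0$, which determines $\deg\mathcal E$.

Consecutive Harder–Narasimhan slopes of $\mathcal F$ differ by at most $2g-2$. Otherwise the corresponding subbundle $\mathcal F'$ would have $\mathrm{Hom}(\mathcal F',(\mathcal F/\mathcal F')\otimes\omega_X)=0$. It would then be preserved by the connection, although it has positive degree.

So the slopes of $\mathcal F$ are bounded below independently of $\xi$. The same holds for $\mathcal E$, since a quotient bundle $\mathcal Q$ of $\mathcal E$ gives the quotient $\mathcal Q^{\otimes N}\otimes L_0^{-1}$ of $\mathcal F$. Serre duality and Riemann–Roch finish the proof. ∎

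Apply the lemma to field-valued points of $\mathrm{LS}$. It shows that $\mathrm{Loc}(W_V(L))$ is a vector bundle of constant rank for $\deg L\ge d_V$. By (R), $\mathrm{Loc}(a)$ is Schur-finite for every compact $a$. This proves the "only if" direction of Theorem C(1).

### 5.2. Functors that come from local systems

Fix irreducible representations $V_1,\dots,V_m$ whose sum is faithful. Let $\mathcal B$ be rigid. Call a tensor functor $f:\mathcal A\to\mathcal B$ *geometric* if each $E_f(\mathcal V_i)\in\mathcal B\otimes\mathrm{QCoh}(X)$ is, Zariski locally on $X$, a retract of a finite sum of copies of the unit.

**Lemma 5.2.** *Put $R=\tau^{\le0}\mathrm{End}_{\mathcal B}(\mathbf 1)$. The map*
$$\sigma\longmapsto\big(\mathcal A\xrightarrow{\mathrm{Loc}}\mathrm{QCoh}(\mathrm{LS})\xrightarrow{\sigma^*}\mathrm{Mod}_R\to\mathcal B\big)$$
*is an equivalence from $\mathrm{LS}(R)$ onto the space of geometric functors. It is natural in $\mathcal B$.*

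*Proof.* Let $Y\to X_{\mathrm{dR}}$ be affine of finite type. The endomorphism algebra of the unit of $\mathcal B\otimes\mathrm{QCoh}(Y)$ is $\mathrm{End}_{\mathcal B}(\mathbf 1)\otimes\mathcal O(Y)$. Its connective cover is $R\otimes\mathcal O(Y)$. Hence the functor
$$\{\text{vector bundles on }\mathrm{Spec}R\times Y\}\longrightarrow\mathcal B\otimes\mathrm{QCoh}(Y)\tag{4}$$
induces equivalences on mapping *spaces*. Its image consists of the retracts of finite sums of the unit. By descent for vector bundles, membership in the image is Zariski local on $Y$.

Since $X$ is smooth, $Y\to X_{\mathrm{dR}}$ lifts to $X$. Since $H$ is linearly reductive, vector bundles on $\mathfrak B_Y$ are compact projective generators. Each is a retract of a finite sum of tensor products of the $\mathcal V_i|_Y$ and their duals.

Thus $f$ is geometric exactly when every functor (2) sends vector bundles into the image of (4). In that case the restriction of (2) to vector bundles factors uniquely through (4). By Tannaka duality [Lu, Chapter 9], such a factorization is the same as a map $\mathrm{Spec}R\times Y\to\mathfrak B_Y$ over $Y$.

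Passing to the limit over $Y$ identifies geometric functors with sections of $\mathfrak B$ over $\mathrm{Spec}R\times X_{\mathrm{dR}}$. ∎

**Lemma 5.3.** *Let $f:\mathcal A\to\mathcal B$ be a tensor functor, where $\mathcal B$ is rigid and all its compact objects are Schur-finite. There is a descendable algebra $S$ such that $\mathcal A\to\mathrm{Mod}_S(\mathcal B)$ is geometric. It is built from frame algebras of objects $f(W_V(L))$ with $\deg L\geq d_V$, by inverting elements of degree $0$ and taking finite products and tensor products.*

*Proof.* We may assume $\mathcal B\ne0$. Fix $V=V_i$ and a finite map $\varphi:X\to\mathbb P^1$. Choose $L$ with $\deg(L\otimes\varphi^*\mathcal O(-1))\ge d_V$, and put
$$W_0=f(W_V(L)),\qquad W_1=f\big(W_V(L\otimes\varphi^*\mathcal O(-1))\big).$$

By Lemma 5.1, each $W_l$ is even of a fixed rank $r_l$ at all points of $\mathcal B$. Apply Proposition 4.2 to $\Lambda^{r_l+1}W_l$ and to the cone of the evaluation map of $\Lambda^{r_l}W_l$. It shows that $\Lambda^{r_l+1}W_l=0$ and that $\Lambda^{r_l}W_l$ is invertible.

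Let $S'$ be the tensor product of the two frame algebras, and put $\mathcal B'=\mathrm{Mod}_{S'}(\mathcal B)$. All compact objects of $\mathcal B'$ are again Schur-finite. Let
$$\mathcal M=S'\otimes\varphi_*(E_f(\mathcal V)\otimes L)\in\mathcal B'\otimes\mathrm{QCoh}(\mathbb P^1).$$
The resolution $\mathcal O(-1,-1)\to\mathcal O$ of the diagonal of $\mathbb P^1$, together with the trivializations of $W_0$ and $W_1$, gives a triangle
$$\mathbf 1^{\oplus r_1}\boxtimes\mathcal O(-1)\longrightarrow\mathbf 1^{\oplus r_0}\boxtimes\mathcal O\longrightarrow\mathcal M .$$

The first arrow is given by two matrices over $H^0\mathrm{End}_{\mathcal B'}(\mathbf 1)$. Let $\Pi$ be the polynomial ring on their entries. We get an algebra map $\Pi\to\mathrm{End}_{\mathcal B'}(\mathbf 1)$. The object $\mathcal M$ is the base change of the cone of the universal map $\mathcal O(-1)^{r_1}\to\mathcal O^{r_0}$ on $\mathrm{Spec}\,\Pi\times\mathbb P^1$.

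Let $h_1,\dots,h_l\in\Pi$ cut out the closed locus over which this universal map fails to be a subbundle inclusion.

At a point $\xi$ of $\mathcal B'$, the specialized map has kernel $\mathcal H^{-1}(\xi\mathcal M)=0$. Its cokernel is $\varphi_*(\mathcal E\otimes L)$, which is locally free. So some $h_t$ is nonzero in $K$. Proposition 4.2 therefore gives
$$\bigotimes_t\mathrm{Cone}(h_t:\mathbf 1\to\mathbf 1)=0\quad\text{in }\mathcal B'.$$
It follows that the finite augmented Čech complex of the localizations $S'[h_t^{-1}]$ is exact. Hence $S''=\prod_tS'[h_t^{-1}]$ is descendable over $S'$, and so in $\mathcal B$.

Over $S'[h_t^{-1}]$, the object $\mathcal M$ is the base change of a vector bundle on $\mathrm{Spec}\,\Pi[h_t^{-1}]\times\mathbb P^1$. Thus over $S''$ it is a retract of a finite sum of units on every affine open of $\mathbb P^1$.

On the open subset of $X$ where $\varphi$ is étale, $S'\otimes E_f(\mathcal V)\otimes L$ is a retract of $\varphi^*\mathcal M$. Indeed, there the diagonal is open and closed in $X\times_{\mathbb P^1}X$. So over $S''$ the object $E_f(\mathcal V)$ has the required form on this open subset.

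Choose finitely many $\varphi$ whose étale loci cover $X$. Let $S$ be the tensor product of the algebras $S''$ over all these $\varphi$ and all $i$. ∎

### 5.3. Proof of Theorem C(1)

Suppose $f(a)$ is Schur-finite for all compact $a$. Replace $\mathcal B$ by the quotient of $\mathcal A$ by the compact objects killed by $f$. Then all compact objects of $\mathcal B$ are Schur-finite.

Take $S$ as in Lemma 5.3, and put
$$\mathcal B^\bullet=\mathrm{Mod}_{S^{\otimes(\bullet+1)}}(\mathcal B),\qquad R^\bullet=\tau^{\le0}\mathrm{End}_{\mathcal B^\bullet}(\mathbf 1).$$
All the functors $\mathcal A\to\mathcal B^n$ are geometric. By the naturality in Lemma 5.2, they define a point $\sigma^\bullet\in\mathrm{Tot}\,\mathrm{LS}(R^\bullet)$. We obtain a tensor functor
$$\psi:\mathrm{QCoh}(\mathrm{LS})\xrightarrow{(\sigma^\bullet)^*}\mathrm{Tot}\,\mathrm{Mod}_{R^\bullet}\longrightarrow\mathrm{Tot}\,\mathcal B^\bullet\simeq\mathcal B .$$
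By construction, $\psi\circ\mathrm{Loc}\simeq f$. ∎

### 5.4. Proof of Theorem C(2)

Let $I_0=\mathcal A^c\cap\ker\mathrm{Loc}$ and $\mathcal B=\mathcal A/I_0$. Let $\ell:\mathcal B\to\mathrm{QCoh}(\mathrm{LS})$ be the induced functor. By §5.1, all compact objects of $\mathcal B$ are Schur-finite. Apply §5.3 to the quotient functor. The universal property of the quotient gives $\psi\ell\simeq\mathrm{id}$.

The functor $\ell$ takes the frame algebras used in Lemma 5.3 to the algebras of functions on frame bundles of vector bundles on $\mathrm{LS}$. Hence $\ell(S)$ is connective, and it is descendable. Let $\mathcal Y^\bullet\to\mathrm{LS}$ be the Čech nerve of its relative spectrum. Then
$$\mathrm{QCoh}(\mathrm{LS})\simeq\mathrm{Tot}\,\mathrm{QCoh}(\mathcal Y^\bullet).$$

Under this equivalence, the identity functor is pullback along the projection $\mathcal Y^\bullet\to\mathrm{LS}$. The functor $\ell\psi$ is pullback along
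$$\mathcal Y^\bullet\to\mathrm{Spec}R^\bullet\xrightarrow{\sigma^\bullet}\mathrm{LS}.$$
By construction, the two maps induce the same compatible family of tensor functors $\mathcal A\to\mathrm{QCoh}(\mathcal Y^\bullet)$.

For any prestack $\mathcal Y$, the space $\mathrm{Map}(\mathcal Y,\mathrm{LS})$ is a union of connected components of the space of tensor functors $\mathcal A\to\mathrm{QCoh}(\mathcal Y)$. For affine $\mathcal Y$ this is Lemma 5.2, and the general case follows by taking limits. So the two maps agree, and $\ell\psi\simeq\mathrm{id}$. ∎

## 6. Proof of Theorem A

Let $I\subset\mathcal A^c$ be the ideal of compact objects acting by zero on $\mathcal C$. By Theorem B, every compact object of $\mathcal A$ becomes Schur-finite in $\mathcal A/I$. By Theorem C(1), the quotient functor $\mathcal A\to\mathcal A/I$ factors through $\mathrm{Loc}$.

Hence $\ker\mathrm{Loc}$ lies in the localizing subcategory generated by $I$. The action is continuous, so this subcategory acts by zero.

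By Theorem C(2), $\mathrm{QCoh}(\mathrm{LS})\simeq\mathrm{Mod}_{\mathbf R}(\mathcal A)$ for an idempotent algebra $\mathbf R\in\mathcal A$. The fibre of $\mathbf 1\to\mathbf R$ lies in $\ker\mathrm{Loc}$, so this map acts on $\mathcal C$ as an isomorphism. The action of $\mathcal A$ therefore factors uniquely through $\mathrm{QCoh}(\mathrm{LS})$. ∎

## References

[AGKRRV] D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, *The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support*, arXiv:2010.01906.

[Bo] E. Bogdanova, *Non-vanishing of quantum geometric Whittaker coefficients*, arXiv:2508.19058.

[BSY] R. Burklund, T. Schlank, A. Yuan, *The chromatic Nullstellensatz*, arXiv:2207.09929.

[De] P. Deligne, *Catégories tensorielles*, Mosc. Math. J. 2 (2002).

[DG1] V. Drinfeld, D. Gaitsgory, *On some finiteness questions for algebraic stacks*, Geom. Funct. Anal. 23 (2013).

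[DG2] V. Drinfeld, D. Gaitsgory, *Geometric constant term functor(s)*, Selecta Math. 22 (2016).

[DHKK] G. Dimitrov, F. Haiden, L. Katzarkov, M. Kontsevich, *Dynamical systems and categories*, Contemp. Math. 621 (2014).

[FL] M. Finkelberg, S. Lysenko, *Twisted geometric Satake equivalence*, J. Inst. Math. Jussieu 9 (2010).

[Ga1] D. Gaitsgory, *On a vanishing conjecture appearing in the geometric Langlands correspondence*, Ann. of Math. 160 (2004).

[Ga2] D. Gaitsgory, *Outline of the proof of the geometric Langlands conjecture for GL(2)*, Astérisque 370 (2015).

[Ga3] D. Gaitsgory, *Sheaves of categories and the notion of 1-affineness*, Contemp. Math. 643 (2015).

[GL] D. Gaitsgory, S. Lysenko, *Parameters and duality for the metaplectic geometric Langlands theory*, arXiv:1608.00284 (corrected version).

[GR] D. Gaitsgory, S. Raskin, *Proof of the geometric Langlands conjecture I: construction of the functor*, arXiv:2405.03599.

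[Iw] I. Iwanari, *Tannaka duality and stable infinity-categories*, J. Topol. 11 (2018); arXiv:1409.3321.

[Lu] J. Lurie, *Spectral Algebraic Geometry*.

[Mat] A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).

[Maz] C. Mazza, *Schur functors and motives*, K-Theory 33 (2004).

[Ne] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. Éc. Norm. Supér. 25 (1992).

[NY] D. Nadler, Z. Yun, *Spectral action in Betti geometric Langlands*, arXiv:1611.04078.

[OA] OpenAI, *Global quantum geometric Langlands at irrational level*, preprint, October 2026, github.com/openai/math.

[Pa] J. Park, *Spectral action in Betti metaplectic Langlands*, arXiv:2611.19626.

[Re] R. Reich, *Twisted geometric Satake equivalence via gerbes on the factorizable Grassmannian*, arXiv:1012.5782.

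[Zh] Y. Zhao, *Tame twistings and Θ-data*, arXiv:2004.09671.
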